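\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,cite}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\begin{document}

\title[2$d$ cubic-quintic NLS above the threshold]{Trichotomy and failure of soliton resolution \\ for the 2d cubic-quintic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We study the cubic-quintic nonlinear Schr\"odinger equation in the plane. By work of Cheng, Carles--Sparber, Murphy, and Yang--Zhang--Liu, all solutions scatter up to and including the mass of the cubic ground state. Here we treat $H^1$ data of arbitrary mass, without symmetry or weights. We prove that every solution either scatters, remains bounded below in $L^4$, or decays in time average without scattering, and that the first two behaviors are stable. It follows that the third behavior occurs at every mass above the threshold, so that soliton resolution fails for this equation. The counterexamples include solutions with Gaussian data that tend to zero in $L^p$ for all $2<p<\infty$ and yet do not scatter.
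\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%
\section{Introduction}\label{S:intro}
This paper concerns the long-time behavior of large solutions to the cubic-quintic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\begin{cases} (i\partial_t + \Delta) u = -|u|^2u + |u|^4 u, \quad (t,x)\in\R\times\R^2, \\
u|_{t=0} = u_0\in H^1(\R^2).
\end{cases}
\end{equation}
The conserved \emph{mass} and \emph{energy} are
\[
M(u) = \int |u|^2\,dx\qtq{and} E(u) = \int \tfrac12|\nabla u|^2 - \tfrac14|u|^4 + \tfrac16 |u|^6\,dx.
\]
Since $\|\nabla u\|_{L^2}^2\leq 2E(u)+\frac{3}{16}M(u)$, all solutions are global and bounded in $H^1$. We work forward in time, and we say that $u$ \emph{scatters} if $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to\infty$.

Let $Q$ be the positive, radial, decaying solution to $-Q+\Delta Q+Q^3=0$. Cheng \cite{Cheng} proved scattering for $M(u_0)<M(Q)$. At $M(u_0)=M(Q)$, scattering was obtained by Carles and Sparber \cite{CarlesSparber} for data of finite variance, by Murphy \cite{Murphy} for radial data, and recently by Yang, Zhang, and Liu \cite{YZL} for all data in $H^1$. At every larger mass there are solitary waves \cite{CarlesSparber}.

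These results determine where scattering first fails, but not what replaces it. The expected answer is given by the \emph{soliton resolution conjecture}, according to which a solution eventually splits into a free wave and finitely many solitary waves. A much weaker form of the conjecture (cf. \cite{Tao}) asks only for $u_+\in L^2$, an integer $N\geq0$, and a compact set $\mathcal K\subset L^2$ such that
\begin{equation}\label{resolution}
u(t)=e^{it\Delta}u_+ +\sum_{j=1}^N w_j(t,\cdot-x_j(t))+o_{L^2}(1)\qtq{as}t\to\infty,\qtq{with} w_j(t)\in\mathcal K.
\end{equation}
This allows for excited states, breathers, and arbitrary trajectories $x_j(t)$.

In this paper, we divide all $H^1$ solutions to \eqref{nls} into three classes, and we show that even \eqref{resolution} fails at every mass above $M(Q)$. Our main result is the following trichotomy.

\begin{theorem}[Trichotomy]\label{T1} For every $u_0\in H^1(\R^2)$, the limit
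\begin{equation}\label{def:beta}
\beta(u_0):=\lim_{T\to\infty}\frac{1}{6T}\int_0^T\|u(t)\|_{L^6}^6\,dt
\end{equation}
exists, and $\beta$ is lower semicontinuous on $H^1$. Exactly one of the following holds.
\begin{itemize}
\item[$(\cS)$] \emph{Scattering:} $u$ scatters.
\item[$(\cT)$] \emph{Trapping:} $\liminf_{t\to\infty}\|u(t)\|_{L^4}^4\geq 4\beta(u_0)>0$.
\item[$(\cE)$] \emph{Evaporation:} $\beta(u_0)=0$, but $u$ does not scatter.
\end{itemize}
Denote the corresponding sets of data by $\cS$, $\cT$, and $\cE$. Then $\cS$ and $\cT$ are open in $H^1$. In particular, their boundaries are contained in $\cE$.
\end{theorem}

For a solitary wave at rest, the virial identity gives $\beta=-E$. We therefore call $\beta$ the \emph{binding energy}. The main content of Theorem~\ref{T1} is that binding energy can be destroyed neither by the passage of time nor by a small perturbation of the data, whatever the solution may look like. As a result, every path from $\cT$ to $\cS$ meets $\cE$, which leads to our second theorem.

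\begin{theorem}[Failure of soliton resolution]\label{T2} If $\phi\in H^1(\R^2)$ and $E(\phi)<0$, then $e^{i\sigma\Delta}\phi\in\cE$ for some $\sigma>0$. In particular, $\cE$ contains radial Schwartz functions of every mass greater than $M(Q)$, and complex Gaussians of every mass greater than $4\pi$. No solution with data in $\cE$ admits a decomposition of the form \eqref{resolution}.
\end{theorem}

Combined with \cite{Cheng, YZL}, this shows that soliton resolution holds for all data of mass $m$ if and only if $m\leq M(Q)$.

The radial examples in Theorem~\ref{T2} decay along all times, and not merely on average. Their failure to scatter is due to a core of mass at least $M(Q)$, which occupies the region $1\ll|x|\ll\sqrt t$.

\begin{theorem}[Radial evaporating solutions]\label{T3} Let $u_0\in\cE$ be radial, with $xu_0\in L^2$. Then
\[
\lim_{t\to\infty}\|u(t)\|_{L^p}=0\qtq{for all}2<p<\infty,
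\]
and there exists $m_*\geq M(Q)$ such that
\begin{equation}\label{core}
\lim_{t\to\infty}\int_{|x|\leq R\sqrt t}|u(t,x)|^2\,dx=m_*\qtq{for all}R>0.
\end{equation}
\end{theorem}

Let us compare these results with earlier work. Trichotomies are known near the ground state in several settings, including the $3d$ radial cubic NLS \cite{NakanishiSchlag} and the critical gKdV equation \cite{MMR}. In those problems the ground state lies on the boundary between the two stable regimes. Likewise, for the $3d$ cubic-quintic NLS, part of the boundary of the scattering region in the mass-energy plane is realized by solitons \cite{KOPV, KMV}. Theorem~\ref{T1} is not perturbative, and it gives a different picture: no solution on the boundary of $\cS$ contains a soliton.

Tao \cite{Tao} established a version of \eqref{resolution} for bounded solutions in dimensions $d\geq5$, for nonlinearities that are mass-supercritical and energy-subcritical. In lower dimensions, the general scattering theory of Liu and Soffer \cite{LiuSoffer} (see also \cite{Soffer}) leaves room for a `weakly localized' part, which may spread as fast as $\sqrt t$. Theorems~\ref{T2} and~\ref{T3} show that a spreading part really occurs for \eqref{nls}. For the $2d$ cubic NLS, one obtains spreading solutions by applying the pseudoconformal symmetry to the log-log blowup solutions of \cite{MerleRaphael}. There the core is a dilate of $Q$, and hence still a soliton up to the symmetries of the equation. Equation \eqref{nls} has neither the scaling nor the pseudoconformal symmetry. Finally, \eqref{core} is a counterpart at infinite time of the nonexistence of self-similar blowup for the mass-critical NLS, proved by Kwak and Kwon \cite{KwakKwon}.

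We now outline the proofs. For data of finite variance, the central quantity is the energy measured relative to the expanding flow $x/t$, namely,
\begin{equation}\label{def:e}
e(t)=\int\tfrac12|Du|^2-\tfrac14|u|^4+\tfrac16|u|^6\,dx,\qtq{where} D=\nabla-\tfrac{ix}{2t}.
\end{equation}
The pseudoconformal identity \cite{GinibreVelo} says that $t^2e(t)$ decreases. This does not prevent a negative $e(t)$ from returning to zero. We will show that $e(t)$ itself, suitably truncated, is almost decreasing.

\emph{Exterior estimates.} In Section~\ref{S:exterior}, we show that no energy escapes at infinite speed (Proposition~\ref{P:tight}). This allows us to truncate \eqref{def:e} at $|x|\sim At$, and thus to work in $H^1$. The argument adapts the incoming/outgoing decomposition and the iteration over nested half-planes used at the threshold mass in \cite{YZL}, which were in turn motivated by \cite{Murphy}.

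\emph{Almost monotonicity.} Section~\ref{S:monotone} contains the main new estimate (Proposition~\ref{P:monotone}). As in \cite{Nakanishi}, we use a virial weight that is convex in space-time. The dangerous term comes from the focusing nonlinearity, and it vanishes wherever the weight is affine. We therefore flatten the weight near the points at which the solution concentrates, in the spirit of Graf's construction in $N$-body scattering \cite{Graf, Derezinski}. We know neither the number of these points nor their motion. Instead of tracking them, we select the flat regions at each time by solving a minimization problem. Since a supremum of convex functions is convex, we never have to differentiate this selection in time.

\emph{The binding energy.} In Section~\ref{S:binding}, we identify the limit of the truncated energy with $-\beta$. The semicontinuity of $\beta$ follows from the uniformity of the error in Proposition~\ref{P:monotone}.

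\emph{Radial solutions.} In Section~\ref{S:radial}, we show that $\beta=0$ implies a scale-invariant Morawetz estimate for radial solutions of finite variance. This lets us take limits at the scale $|x|\sim\sqrt t$, and a unique continuation estimate from \cite{KPV} forces the limits to vanish. The three theorems are then deduced in Section~\ref{S:conclusion}.

We close with some questions that remain open. We do not prove that trapped solutions resolve into solitons. We also do not know whether $\cE$ has empty interior; thus our results leave open the possibility that soliton resolution holds for generic data. For general data in $\cE$, we obtain decay only in time average. Finally, for masses close to $M(Q)$ we expect that $m_*=M(Q)$ in Theorem~\ref{T3}, with the core converging to $Q$ after rescaling.

%%%%%%%%%%%%%%%%%
\section{Notation and preliminaries}\label{S:notation}

The notation $X\lesssim Y$ means $X\leq CY$, where $C$ may depend on an upper bound for $\|u_0\|_{H^1}$. We abbreviate $M=M(u)$ and $E=E(u)$. We fix a smooth, radial, radially nonincreasing function $\chi$, equal to one for $|x|\leq1$ and to zero for $|x|\geq2$, and we set
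\[
\chi_R(x)=\chi(x/R)\qtq{and}\chi_R^c=1-\chi_R.
\]

We will use the sharp Gagliardo--Nirenberg inequality \cite{Weinstein}
\begin{equation}\label{GN}
\|f\|_{L^4}^4\leq 2\tfrac{M(f)}{M(Q)}\|\nabla f\|_{L^2}^2
\end{equation}
and, for radial $f$, the Strauss inequality \cite{Strauss}
\begin{equation}\label{strauss}
\|f\|_{L^\infty(|x|>r)}^2\lesssim r^{-1}\|f\|_{L^2(|x|>r)}\bigl\|\nabla|f|\bigr\|_{L^2(|x|>r)}.
\end{equation}
Note that $|\nabla|f||\leq|Df|$, with $D$ as in \eqref{def:e}.

\subsection{Local theory} The following facts are standard (see \cite{Cazenave}). Solutions to \eqref{nls} depend continuously on the data in $H^1$, locally uniformly in time. The flow preserves radial symmetry, $H^2$ regularity, and finite variance. By the subcritical local theory,
\begin{equation}\label{unit}
\sup_{t}\|u\|_{L^4([t,t+1];W^{1,4}(\R^2))}\lesssim1.
\end{equation}

Write $F(u)=-|u|^2u+|u|^4u$ and $V=|u|^2+|u|^4$, so that
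\[
|F(u)|\leq V|u|\qtq{and}|\nabla F(u)|\lesssim V|\nabla u|.
\]
The inequality $\|f\|_{L^8}^2\lesssim\|f\|_{L^4}\|\nabla f\|_{L^2}$ holds on $\R^2$ and, by reflection, on any half-plane. For any such domain $\Omega$ we therefore have
\begin{equation}\label{V}
\|V(t)\|_{L^2(\Omega)}\lesssim\|u(t)\|_{L^4(\Omega)}^2.
\end{equation}

\begin{lemma}[Scattering criterion]\label{L:criterion} There exists $\eta_0>0$, depending only on an upper bound for $\|u_0\|_{H^1}$, such that $u$ scatters if
\begin{equation}\label{small}
\|e^{it\Delta}u(T)\|_{L^4_{t,x}([0,\infty)\times\R^2)}<\eta_0\qtq{for some}T\geq0.
\end{equation}
Consequently, $\cS$ is open, and $u$ scatters whenever
\[
\liminf_{t\to\infty}\|u(t)-e^{it\Delta}u_+\|_{L^2}=0\qtq{for some}u_+\in L^2.
\]
\end{lemma}

\begin{proof} By \eqref{V}, we have $\|F(u)\|_{L^{4/3}_{t,x}}\lesssim\|u\|_{L^4_{t,x}}^3$ on any time interval. Strichartz estimates and a continuity argument give $\|u\|_{L^4_{t,x}}\leq2\eta_0$ on $[T,\infty)$, whence $\|V\|_{L^2_{t,x}}\lesssim\eta_0^2$. A second application of Strichartz gives $\nabla u\in L^4_{t,x}$. Thus $F(u)$ and $\nabla F(u)$ belong to $L^{4/3}_{t,x}$, and $u$ scatters. The last hypothesis of the lemma implies that the norm in \eqref{small} tends to zero along a sequence $T\to\infty$. This applies in particular to scattering solutions, and \eqref{small} is an open condition.
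\end{proof}

\subsection{Virial identities} Let $b(t,x)$ be smooth and real-valued, with all derivatives of positive order bounded in $x$, locally uniformly in $t>0$. Define
\[
I_b(t)=\int b_t|u|^2+2\nabla b\cdot\Im(\bar u\nabla u)\,dx.
\]
If $b$ is bounded or $xu_0\in L^2$, then $I_b=\frac{d}{dt}\int b|u|^2\,dx$. The local conservation laws for mass and momentum give
\begin{equation}\label{virial}
I_b'(t)=\int \mathcal{H}_b(u)-(\Delta^2b)|u|^2+\Delta b\,\bigl[-|u|^4+\tfrac43|u|^6\bigr]\,dx,
\end{equation}
where
\[
\mathcal{H}_b(u)=b_{tt}|u|^2+4\nabla b_t\cdot\Im(\bar u\nabla u)+4\Re (b_{jk}\bar u_ju_k).
\]
This is the Hermitian form of the space-time Hessian of $b$, evaluated at the vector $(u,-2i\nabla u)$. Hence $\mathcal H_b(u)\geq0$ when $b$ is convex in $(t,x)$.

If $xu_0\in L^2$, we may also use $b=|x|^2/t$, for which $\mathcal H_b(u)=\frac8t|Du|^2$ and $I_b=8(E-e)$. In this case \eqref{virial} integrates to the pseudoconformal identity
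\begin{equation}\label{pc}
e(t)=\frac{\|xu_0\|_{L^2}^2}{8t^2}-\mu(t),\qtq{where}\mu(t):=\frac1{3t^2}\int_0^ts\|u(s)\|_{L^6}^6\,ds.
\end{equation}
We use the notation $\mu(t)$ for all $H^1$ solutions.

Taking $b=\zeta(x)^2$ or $b=\zeta(x/t)^2$ for a smooth cutoff $\zeta$, we also obtain
\begin{equation}\label{flux}
\bigl|\tfrac{d}{dt}\|\zeta u\|_{L^2}\bigr|\leq2\|\nabla\zeta\cdot\nabla u\|_{L^2},\qquad
\bigl|\tfrac{d}{dt}\|\zeta(\tfrac xt) u\|_{L^2}\bigr|\leq\tfrac2t\|(\nabla\zeta)(\tfrac xt)\cdot Du\|_{L^2}.
\end{equation}

\subsection{Unique continuation} In Section~\ref{S:radial} we need the following estimate of Kenig, Ponce, and Vega. It is stated in \cite{KPV} on the interval $[0,1]$; the general case follows by scaling.

\begin{lemma}[Two-time estimate, \cite{KPV}]\label{L:KPV} There exist absolute constants $\eps_0,C>0$ with the following property. Let $f\in C([s_0,s_1];L^2(\R^2))$ solve
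\[
(i\partial_s+\Delta)f=Uf+H,\qtq{with}\|U\|_{L^1_sL^\infty_y}\leq\eps_0\qtq{and}H\in L^1_sL^2_y.
\]
Then for every $\gamma\in\R$ for which the right-hand side is finite,
\[
\|e^{\gamma y_1}f\|_{L^\infty_sL^2_y}\leq C\bigl\{\|e^{\gamma y_1}f(s_0)\|_{L^2}+\|e^{\gamma y_1}f(s_1)\|_{L^2}+\|e^{\gamma y_1}H\|_{L^1_sL^2_y}\bigr\}.
\]
\end{lemma}

Applying a Galilean transformation and sending $\gamma\to\infty$, we obtain the following \emph{support property}. Let $l(s)$ be an affine function. If $H$ vanishes on $\{y_1>l(s)\}$, and $f$ vanishes there at $s=s_0$ and $s=s_1$, then $f$ vanishes there for all $s\in[s_0,s_1]$.

%%%%%%%%%%%%%%%%%
\section{Exterior estimates}\label{S:exterior}

In this section we control the solution in the region $|x|>At$ for large $A$. We start with a bound on dyadic time intervals, which is locally uniform in the data.

\begin{lemma}[Dyadic smallness]\label{L:dyadic} Let $u_0\in H^1$ and $\eta>0$. There exist $A>0$ and an open neighborhood $\cU$ of $u_0$ in $H^1$ such that all solutions with data in $\cU$ obey
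\[
\|u\|_{L^4_{t,x}([T,2T]\times\{x\cdot\omega>AT\})}\leq\eta\qtq{for all}T\geq1\qtq{and}|\omega|=1.
\]
\end{lemma}

\begin{proof} We may assume that $\eta$ is small, and we write $x_1=x\cdot\omega$. Let $0<\eps\ll\eta$. By \eqref{flux}, we may choose $A_1$ and $\cU$ so that
\[
\|u(t)\|_{L^2(|x|>A_1T)}\leq\eps\qtq{for}0\leq t\leq2T,\quad T\geq1.
\]
Let $Y(R)=\|u\|_{L^4_{t,x}([T,2T]\times\{x_1>R\})}^4$. We claim that for $R\geq A_1T$ and integers $n\geq1$,
\begin{equation}\label{halve}
Y(R)\leq n\eta^4\implies Y(R+d)\leq\tfrac n2\eta^4,\qtq{where}d=\tfrac{T}{\eps\sqrt n}.
\end{equation}

To see this, split $[T,2T]$ into at most $2n$ intervals $I$ such that $|I|\leq T/n$ and $\|u\|_{L^4_{t,x}(I\times\{x_1>R\})}\leq\eta$. Let $\zeta(x_1)$ increase smoothly from zero to one on $[R,R+d]$, with $|\zeta^{(k)}|\lesssim d^{-k}$. Then
\[
(i\partial_t+\Delta)(\zeta u)=\zeta F(u)+2\zeta'\partial_1u+\zeta''u.
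\]
We place the first term in $L^{4/3}_{t,x}$, using \eqref{V}, and the others in $L^1_tL^2_x$. Strichartz estimates on $I$ yield
\[
\|\zeta u\|_{L^4_{t,x}}\lesssim\eps+\eta^2\|\zeta u\|_{L^4_{t,x}}+\tfrac Tn(d^{-1}+d^{-2})\lesssim\eps+\eta^2\|\zeta u\|_{L^4_{t,x}}.
\]
Thus $Y(R+d)\lesssim n\eps^4$, which gives \eqref{halve}.

As $Y(A_1T)$ is finite, we may apply \eqref{halve} successively with $n=2^k,2^{k-1},\dots,2$ for some large $k$. The widths $d$ sum to at most $3T/\eps$, regardless of $k$. The lemma follows with $A=A_1+3/\eps$.
\end{proof}

Next we separate incoming and outgoing waves, following \cite{YZL}. Let $p$ be smooth, with $p=0$ on $(-\infty,\frac13]$ and $p=1$ on $[\frac23,\infty)$. Given $a\in\R$ and $0<\delta\leq1$, let $P^+$ be the Fourier multiplier with symbol $p(\frac{2\xi_1-a}{\delta})$, and let $P^-=1-P^+$. Set
\[
G(t,s)=\begin{cases}-iP^-e^{i(t-s)\Delta}& s<t,\\ \phantom{-}iP^+e^{i(t-s)\Delta}& s>t.\end{cases}
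\]
If $(i\partial_t+\Delta)z=N$, then for $T_0\leq t\leq T_1$ the Duhamel formula gives
\begin{equation}\label{inout}
z(t)=P^-e^{i(t-T_0)\Delta}z(T_0)+P^+e^{i(t-T_1)\Delta}z(T_1)+\int_{T_0}^{T_1}G(t,s)N(s)\,ds.
\end{equation}
The operators $P^\pm$ are bounded on $L^r$ for $1<r<\infty$, uniformly in $a$ and $\delta$. Hence
\begin{equation}\label{dispersive}
\|G(t,s)\|_{L^{r'}\to L^r}\lesssim|t-s|^{-(1-\frac2r)}\qtq{for}2\leq r<\infty.
\end{equation}

\begin{lemma}[Mismatch estimates]\label{L:mismatch} For $t,s\geq1$, the operator
\[
\tilde G(t,s)=\mathbf 1_{\{x_1>(a+\delta)t\}}G(t,s)\mathbf 1_{\{x_1\leq as\}}
\]
satisfies
\[
\|\tilde G(t,s)\|_{L^2\to L^2}\lesssim(\delta^2s)^{-8}\qtq{and}\|\tilde G(t,s)\|_{L^{4/3}\to L^4}\lesssim\delta^{-4}s^{-2}|t-s|^{-\frac12}.
\]
\end{lemma}

\begin{proof} The second bound follows by interpolating the first with \eqref{dispersive} for $r=6$. For the first bound we may ignore the unitary evolution in $x_2$. Write the difference of the $x_1$ variables as $y+a(t-s)$, so that $y\geq\delta t$, and substitute $2\xi_1=a+\delta\kappa$. Up to a factor of constant modulus, the kernel is
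\[
\delta\int p^\pm(\kappa)e^{i\Theta(\kappa)}\,d\kappa,\qtq{where}\Theta'(\kappa)=\tfrac\delta2\bigl[y-\delta\kappa(t-s)\bigr],
\]
with $p^+=p$ and $p^-=1-p$. On the support of the integrand we have either $s>t$ and $\kappa\geq\frac13$, or $s<t$ and $\kappa\leq\frac23$. In both cases,
\[
\Theta'\gtrsim\delta\bigl[y+\delta\max\{t,s\}+\delta|\kappa||t-s|\bigr],\qtq{so that}|\Theta''|\lesssim\langle\kappa\rangle^{-1}\Theta'.
\]
Each integration by parts therefore gains a factor of $[\langle\kappa\rangle\delta(y+\delta s)]^{-1}$. Nine of them bound the kernel by $C\delta[\delta(y+\delta s)]^{-9}$, and we conclude by Young's inequality.
\end{proof}

\begin{proposition}[No energy at infinite speed]\label{P:tight} For any solution $u$ to \eqref{nls}, the quantity
\[
\tau_A(t):=\int_{|x|>At}|\nabla u|^2+A^2|u|^2+|u|^4+|u|^6\,dx
\]
obeys $\lim_{A\to\infty}\limsup_{t\to\infty}\tau_A(t)=0$.
\end{proposition}

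\begin{proof} Let $z=(u,\nabla u)$ and $N=(i\partial_t+\Delta)z$, so that $|N|\lesssim V|z|$. By \eqref{unit} and Sobolev embedding, $N$ is uniformly bounded in $L^{4/3}_{t,x}\cap L^1_tL^2_x$ on unit time intervals. Let
\[
\Omega_a=\{(t,x):t\geq1,\ x_1>at\}.
\]

\emph{A global space-time bound.} Let $\eta>0$ be small, and let $A_*$ be the constant from Lemma~\ref{L:dyadic}. Fix $T_1>1$ and set
\[
X(a)=\|z\|_{L^4(\Omega_a\cap\{t\leq T_1\})}<\infty.
\]
We claim that, with $C$ independent of $\eta$ and $T_1$,
\begin{equation}\label{nested}
X(a+\delta)\leq C\delta^{-4}+C\eta^2X(a)\qtq{for}a\geq A_*,\quad 0<\delta\leq1.
\end{equation}

We use \eqref{inout} with $T_0=1$. The free terms are bounded by Strichartz. The part of $N$ outside $\Omega_a$ contributes $O(\delta^{-4})$, by Lemma~\ref{L:mismatch} and the Hardy--Littlewood--Sobolev inequality. By \eqref{dispersive}, the remaining part is bounded in $L^4_x$ by a multiple of
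\[
g(t)=\int_1^{T_1}|t-s|^{-\frac12}\|N(s)\|_{L^{4/3}(x_1>as)}\,ds.
\]
Let $I_k=[2^k,2^{k+1}]\cap[1,T_1]$, and let $X_k$ be the $L^4$ norm of $z$ on $\Omega_a\cap\{t\in I_k\}$. By \eqref{V} and Lemma~\ref{L:dyadic}, the $L^{4/3}$ norm of $N$ on this set is $O(\eta^2X_k)$. Using Hardy--Littlewood--Sobolev when $|j-k|\leq1$ and H\"older's inequality otherwise, we find
\[
\|g\|_{L^4(I_j)}\lesssim\eta^2\sum_k2^{-|j-k|/4}X_k.
\]
Taking the $\ell^4$ norm in $j$ proves \eqref{nested}.

Now fix $\eta$ so that $C\eta^2\leq\frac1{32}$, and let $a_n=A_*+2^{-n}$. Then
\[
X(a_n)\leq C16^{n+1}+\tfrac1{32}X(a_{n+1})\qtq{and}X(a_n)\leq X(A_*)<\infty.
\]
Iterating gives $X(a_0)\lesssim1$, uniformly in $T_1$. Thus $z\in L^4(\Omega_{a_0})$, and \eqref{V} implies $N\in L^{4/3}(\Omega_{a_0})$.

\emph{The kinetic energy.} We return to \eqref{inout}, now with $a=a_0$ and $\delta=1$. By Strichartz and Lemma~\ref{L:mismatch}, the norm of the integral in $L^2(x_1>(a_0+1)t)$ is at most
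\[
\eps(T_0):=C\|N\|_{L^{4/3}(\Omega_{a_0}\cap\{t\geq T_0\})}+C\int_{T_0}^\infty s^{-8}\|N(s)\|_{L^2}\,ds,
\]
which tends to zero as $T_0\to\infty$. Let $T_1\to\infty$ along a sequence for which $e^{-iT_1\Delta}z(T_1)$ converges weakly in $L^2$. We obtain $f\in L^2$, depending on $T_0$, such that
\[
\|z(t)-e^{it\Delta}f\|_{L^2(x_1>(a_0+1)t)}\leq\eps(T_0)\qtq{for all}t\geq T_0.
\]
Recall that $\|e^{it\Delta}f\|_{L^2(|x|>At)}\to\|\hat f\|_{L^2(|\xi|>A/2)}$ as $t\to\infty$. We send $t$, $A$, and $T_0$ to infinity, in this order, and repeat the argument with $x_1$ replaced by $-x_1$ and $\pm x_2$. This shows that
\[
k(A):=\limsup_{t\to\infty}\|\nabla u(t)\|_{L^2(|x|>At)}\to0\qtq{as}A\to\infty.
\]

\emph{The remaining terms.} Applying \eqref{flux} on $[0,T]$ with $\zeta=\chi^c_{AT/2}$, we get
\[
A\|u(T)\|_{L^2(|x|>AT)}\lesssim A\|u_0\|_{L^2(|x|>AT/2)}+\frac1T\int_0^T\|\nabla u(t)\|_{L^2(|x|>At/2)}\,dt.
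\]
The limit superior of the right-hand side as $T\to\infty$ is at most $k(A/2)$. Finally, the $L^4$ and $L^6$ terms in $\tau_A$ are $O(\|u(t)\|_{L^2(|x|>At)})$ by Cauchy--Schwarz and Sobolev embedding.
\end{proof}

%%%%%%%%%%%%%%%%%
\section{Almost monotonicity}\label{S:monotone}

Fix a smooth radial function $\varphi_1$ with $\varphi_1(y)=|y|^2$ for $|y|\leq1$, whose radial derivative is concave, nondecreasing, and constant for $|y|\geq2$. For $A\geq1$, let $\varphi_A(y)=A^2\varphi_1(y/A)$. This function is convex and Lipschitz in $y$, and it is nondecreasing in $A$. We define the truncation of \eqref{def:e} by
\begin{equation}\label{def:eA}
e_A(t)=E-\tfrac18I_b(t),\qtq{where}b(t,x)=t\varphi_A(x/t).
\end{equation}
For fixed $A$ and $t$, this is a continuous function of $u_0\in H^1$. As $b$ is a linear combination of $|x|$ and $t$ for $|x|\geq 2At$, we see from \eqref{virial} that
\begin{equation}\label{eA-bounds}
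|e_A(t)|+t|e_A'(t)|\lesssim_A1\qtq{for}t\geq1.
\end{equation}

\begin{proposition}[Almost monotonicity]\label{P:monotone} Let $u_0\in H^1$. There exist $A_0$ and an open neighborhood $\cU$ of $u_0$ with the following property. For each $A\geq A_0$ there exists $C_A$ such that all solutions with data in $\cU$ obey
\[
e_A(t_2)\leq e_A(t_1)+C_At_1^{-\frac1{60}}\qtq{for all}1\leq t_1\leq t_2.
\]
\end{proposition}

By Lemma~\ref{L:dyadic}, we may choose $A_0\geq10$ and a bounded $\cU$ so that
\begin{equation}\label{ext-L4}
\int_T^{4T}\int_{|x|>(A_0-6)t}|u|^4\,dx\,dt\leq1\qtq{for all}T\geq1.
\end{equation}
For the rest of this section we fix $A\geq A_0$ and write $\varphi=\varphi_A$. Constants may depend on $A$ and $\cU$, but on nothing else. By continuous dependence, we may then assume that the data belong to $H^2$ and have finite variance.

Let $T$ be large and $t\in[T,4T]$. We set
\[
h=T^{-\frac1{10}},\qquad\ell=h^4T=T^{\frac35},\qquad r=\ell/t\leq h^4.
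\]
Let $\theta_\ell=\ell^{-2}\theta(\cdot/\ell)$, where $\theta\geq0$ is smooth, radial, supported in the unit ball, and has integral one. We let $\nu_t$ be the image of the measure $(|u(t)|^2*\theta_\ell)\,dx$ under the map $x\mapsto x/t$. It has total mass $M$.

We call a set $\cC$ \emph{admissible} if it is a finite (possibly empty) subset of $\{|y|\leq A-1\}$. For such a set, define
\[
q_\cC(y)=\min\{h,\dist(y,\cC)^2\}\qtq{and}\varphi_\cC=\varphi-q_\cC.
\]
Writing $L_c(y)=2c\cdot y-|c|^2$ for the tangent plane of $\varphi$ at $c$, we have
\begin{equation}\label{max}
\varphi_\cC=\max\bigl\{\varphi-h,\ \max_{c\in\cC}L_c\bigr\}.
\end{equation}
Indeed, the convex function $\varphi-L_c$ equals $|y-c|^2$ for $|y-c|\leq1$, and hence is at least one elsewhere. In particular, $\varphi_\cC$ is convex.

We call $\cC$ \emph{optimal at time $t$} if it minimizes
\[
J_t(\cC)=\int q_\cC\,d\nu_t+\tfrac1{16}h^2\,\#\cC
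\]
among admissible sets. Since $J_t(\emptyset)=hM$, only sets of bounded cardinality compete, and so an optimal set exists by compactness. The next lemma says that an optimal weight is flat wherever the solution concentrates.

\begin{lemma}[Optimal weights]\label{L:optimal} Let $T$ be sufficiently large, and let $\cC$ be optimal at time $t$.
\begin{itemize}
\item[(i)] For all $\xi\in\R^2$ with $|\xi|\leq1$,
\[
\int_{|y|\leq A-4}\bigl[\varphi_\cC(y+\xi)+\varphi_\cC(y-\xi)-2\varphi_\cC(y)\bigr]\,d\nu_t(y)\leq2M|\xi|^2.
\]
\item[(ii)] If $|y_0|\leq A-6$ and the ball $B=B(y_0,2r)$ satisfies $\nu_t(B)\geq h$, then $\varphi_\cC$ is affine on $B$.
\end{itemize}
\end{lemma}

\begin{proof} (i) Form $\cC(\xi)$ by translating by $\xi$ those points of $\cC$ that satisfy $|c|\leq A-2$, leaving the others in place. This set is admissible, and $\#\cC(\xi)\leq\#\cC$. For each $y$, the function $\xi\mapsto|\xi|^2-q_{\cC(\xi)}(y)$ is a maximum of convex functions. Therefore
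\[
g(y):=2|\xi|^2+2q_\cC(y)-q_{\cC(\xi)}(y)-q_{\cC(-\xi)}(y)\geq0.
\]
By optimality, $\int g\,d\nu_t\leq2M|\xi|^2$. If $|y|\leq A-4$, the points left in place are too far away to matter, and so $q_{\cC(\pm\xi)}(y)=q_\cC(y\mp\xi)$. For such $y$, the integrand in (i) equals $g(y)$.

(ii) We compare $\cC$ with the sets obtained by adding and by deleting a point. First suppose that $\dist(y_0,\cC)\geq\frac12\sqrt h$. Then $q_\cC\geq\frac15h$ on $B$, whereas $q_{\cC\cup\{y_0\}}\leq4r^2$ on $B$. Adding $y_0$ to $\cC$ would thus lower $J_t$ by at least $h(\frac15h-4r^2)-\frac1{16}h^2>0$, which is impossible. It follows that
\begin{equation}\label{near}
\dist(y,\cC)<\sqrt h\qtq{and}\varphi_\cC(y)=\max_{c\in\cC}L_c(y)\qtq{for all}y\in B.
\end{equation}

Next, let $c\neq c'$ be points of $\cC$. Deleting $c$ increases $\dist(\cdot,\cC)$ by at most $|c-c'|$, and hence increases $q_\cC$ by at most $2\sqrt h|c-c'|$. Optimality gives $\frac1{16}h^2\leq2M\sqrt h|c-c'|$, so that
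\begin{equation}\label{separated}
|c-c'|\gtrsim h^{\frac32}.
\end{equation}

Suppose now that $\varphi_\cC$ is not affine on $B$. Then there are two distinct points $c,c'\in\cC$, each of which attains the maximum in \eqref{near} somewhere in $B$. In particular, $|c-c'|\leq3\sqrt h$. On $B$, the function
\[
\varphi_\cC(y)-L_c(y)=|y-c|^2-\dist(y,\cC)^2
\]
has Lipschitz constant $O(\sqrt h)$ and vanishes at some point. It is therefore $O(r\sqrt h)$, and the same holds with $c'$ in place of $c$. By \eqref{max}, for $y\in B$ the integrand in (i) is at least
\[
L_c(y+\xi)+L_{c'}(y-\xi)-2\varphi_\cC(y)\geq2(c-c')\cdot\xi-Cr\sqrt h.
\]
As this integrand is nonnegative everywhere, (i) yields
\[
h\bigl[2(c-c')\cdot\xi-Cr\sqrt h\bigr]\leq2M|\xi|^2.
\]
Since $h\leq\nu_t(B)\leq M$, we may take $\xi=\frac h{2M}(c-c')$. This gives
\[
h|c-c'|^2\lesssim r\sqrt h\leq h^{\frac92},
\]
which contradicts \eqref{separated} for small $h$.
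\end{proof}

We now turn $\varphi_\cC$ into a virial weight by setting
\[
b_\cC(t,\cdot)=\bigl[t\varphi_\cC(\cdot/t)\bigr]*\theta_\ell,\qtq{so that}\int b_\cC|u|^2\,dx=t\int\varphi_\cC\,d\nu_t.
\]
The function $t\varphi_\cC(x/t)$ is convex in $(t,x)$, being a supremum of linear functions, and hence so is $b_\cC$. The formula $b_\cC(t,x)=t^3\int\varphi_\cC(y)\theta_\ell(x-ty)\,dy$ shows that $b_\cC$ is smooth in $(t,x)$. As $q_\cC-h$ has compact support, \eqref{virial} applies to $b_\cC$.

\begin{lemma}[Virial estimate]\label{L:flat-virial} There is a continuous function $\eps:[T,4T]\to[0,\infty)$ with $\int_T^{4T}\eps(t)\,dt\lesssim T^{-\frac1{30}}$ such that
\[
I_{b_\cC}'(t)\geq-\eps(t)\quad\text{whenever $\cC$ is optimal at time $t$.}
\]
Here $\cC$ is held fixed in taking the derivative.
\end{lemma}

\begin{proof} Since $0\leq q_\cC\leq h$, placing the derivatives that fall on $q_\cC$ onto the mollifier gives
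\[
0\leq\Delta b_\cC\lesssim T^{-1}+hT\ell^{-2}\lesssim T^{-\frac3{10}}\qtq{and}|\Delta^2b_\cC|\lesssim T^{-3}+hT\ell^{-4}\lesssim T^{-\frac32}.
\]
By \eqref{virial} and convexity,
\begin{equation}\label{flat1}
I_{b_\cC}'\geq-CT^{-\frac32}-CT^{-\frac3{10}}\int_{|x|>(A-6)t}|u|^4\,dx-\int_{|x|\leq(A-6)t}\Delta b_\cC\,|u|^4\,dx.
\end{equation}

To estimate the last term, write $b_\cC(t,x)=t\Psi(x/t)$ with $\Psi=\varphi_\cC*\theta_r$. Second differences of $\varphi_\cC$ are nonnegative, so Lemma~\ref{L:optimal}(i) implies
\[
\int_{|x|\leq(A-6)t}\bigl[\Psi(\tfrac xt+\xi)+\Psi(\tfrac xt-\xi)-2\Psi(\tfrac xt)\bigr]|u|^2\,dx\leq2M|\xi|^2.
\]
Dividing by $|\xi|^2$ and letting $\xi\to0$ along each coordinate axis, we obtain
\begin{equation}\label{flat2}
\int_{|x|\leq(A-6)t}\Delta b_\cC\,|u|^2\,dx\leq\frac{4M}t.
\end{equation}

Now suppose that $|x|\leq(A-6)t$ and $\Delta b_\cC(t,x)\neq0$. Then $\varphi_\cC$ is not affine on $B(x/t,2r)$. By Lemma~\ref{L:optimal}(ii),
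\[
\int_{B(x,\ell)}|u(t)|^2\leq\nu_t\bigl(B(x/t,2r)\bigr)<h.
\]
Morrey's inequality on the ball of radius $\sigma=h^{1/3}\leq\ell$ now gives
\begin{equation}\label{flat3}
|u(t,x)|\lesssim\sigma^{-1}\|u(t)\|_{L^2(B(x,\sigma))}+\sigma^{\frac12}\|\nabla u(t)\|_{L^4}\lesssim h^{\frac16}\bigl(1+\|\nabla u(t)\|_{L^4}\bigr).
\end{equation}
In view of \eqref{flat1}--\eqref{flat3}, we may take
\[
\eps(t)=CT^{-\frac{31}{30}}\bigl(1+\|\nabla u(t)\|_{L^4}^2\bigr)+CT^{-\frac3{10}}\int_{|x|>(A-6)t}|u|^4\,dx.
\]
This is continuous because $u\in C_tH^2_x$, and the bound on its integral follows from \eqref{unit} and \eqref{ext-L4}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:monotone}] Let $W(t)=\int t\varphi(x/t)|u|^2\,dx$, so that $W'=8(E-e_A)$. For $t\in[T,4T]$, define
\[
W_\cC(t)=\int b_\cC|u|^2\,dx-\tfrac1{16}h^2t\,\#\cC+\int_T^t(t-s)\eps(s)\,ds\qtq{and}\tilde W=\sup_\cC W_\cC,
\]
where the supremum is over admissible sets. The first two terms of $W_\cC$ add up to $t\int\varphi\,d\nu_t-tJ_t(\cC)$. Thus the supremum is attained at any optimal set. Moreover, $\tilde W$ is continuous, since the functions $q_\cC$ are uniformly bounded and uniformly Lipschitz. As $\varphi$ is Lipschitz and $0\leq\min J_t\leq hM$, we have
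\begin{equation}\label{close}
|\tilde W-W|\lesssim\ell+hT+T^{\frac{29}{30}}\lesssim T^{\frac{29}{30}}.
\end{equation}

We claim that $\tilde W$ is convex. If not, there are $\lambda>0$ and an affine function $l$ such that $\tilde W+\lambda t^2-l$ has a local maximum at some $t_0\in(T,4T)$. Let $\cC$ be optimal at time $t_0$. Then $W_\cC\leq\tilde W$, with equality at $t_0$, so that $W_\cC+\lambda t^2-l$ also has a local maximum at $t_0$. But Lemma~\ref{L:flat-virial} shows that its second derivative at $t_0$ is at least $2\lambda$. This proves the claim.

Let $d=T^{\frac{59}{60}}$. By \eqref{eA-bounds} and \eqref{close}, for $t\in[T,2T]$ we have
\[
W'(t)=\frac{W(t+d)-W(t)}d+O\Bigl(\frac dT\Bigr)=\frac{\tilde W(t+d)-\tilde W(t)}d+O(T^{-\frac1{60}}).
\]
The last difference quotient is nondecreasing in $t$. Hence
\[
e_A(t)\leq e_A(T)+CT^{-\frac1{60}}\qtq{for}t\in[T,2T].
\]
By \eqref{eA-bounds}, this extends from large $T$ to all $T\geq1$. Summing over $T=2^kt_1$ completes the proof.
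\end{proof}

%%%%%%%%%%%%%%%%%
\section{The binding energy}\label{S:binding}

In this section we combine Propositions~\ref{P:tight} and~\ref{P:monotone}.

\begin{proposition}[Binding energy]\label{P:binding} For every $u_0\in H^1$, the limit \eqref{def:beta} exists, and
\begin{equation}\label{binding}
\lim_{t\to\infty}\mu(t)=\beta(u_0)\leq\tfrac14\liminf_{t\to\infty}\|u(t)\|_{L^4}^4.
\end{equation}
Moreover, $\beta$ is lower semicontinuous on $H^1$.
\end{proposition}

\begin{proof} For $A\geq A_0$, Proposition~\ref{P:monotone} and \eqref{eA-bounds} show that $e_A(t)$ has a finite limit $e_A(\infty)$ as $t\to\infty$.

\emph{Identification of the limit.} The weight $b$ in \eqref{def:eA} equals $|x|^2/t$ for $|x|\leq At$. Elsewhere, for $t,A\geq1$, it obeys
\[
|b_t|+t|b_{tt}|\lesssim A^2,\quad|\nabla b|+t|\nabla b_t|\lesssim A,\quad t|\nabla^2b|+t|\Delta^2b|\lesssim1.
\]
Thus \eqref{def:eA} and \eqref{virial} give, with constants independent of $A$,
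\begin{align}
e_A(t)&=\int_{|x|\leq At}\tfrac12|Du|^2\,dx-\tfrac14\|u\|_{L^4}^4+\tfrac16\|u\|_{L^6}^6+O(\tau_A(t)),\label{eA1}\\
-te_A'(t)&=\int_{|x|\leq At}|Du|^2\,dx-\tfrac12\|u\|_{L^4}^4+\tfrac23\|u\|_{L^6}^6+O(\tau_A(t)).\nonumber
\end{align}
It follows that $(t^2e_A)'=-\frac t3\|u\|_{L^6}^6+O(t\tau_A)$. Integrating, we obtain
\[
\limsup_{t\to\infty}|e_A(\infty)+\mu(t)|\lesssim\limsup_{t\to\infty}\tau_A(t).
\]
By Proposition~\ref{P:tight}, $\mu(t)$ therefore converges to some $\beta\geq0$, and
\begin{equation}\label{A-limit}
\lim_{A\to\infty}e_A(\infty)=-\beta.
\end{equation}
This $\beta$ is the limit in \eqref{def:beta}, since
\[
\int_1^T\|u\|_{L^6}^6\,dt=\int_1^T\tfrac3t(t^2\mu)'\,dt=3T\mu(T)-3\mu(1)+3\int_1^T\mu\,dt=6\beta T+o(T).
\]
The inequality in \eqref{binding} follows from \eqref{eA1}, \eqref{A-limit}, and Proposition~\ref{P:tight}.

\emph{Monotonicity in $A$.} Let $A_0\leq A\leq A'\leq B$ and $g=\varphi_{A'}-\varphi_A\geq0$. We write
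\[
8(e_A-e_{A'})=I_{b^1}+I_{b^2},\qtq{where}b^1=t(\chi_Bg)(\tfrac xt)\qtq{and}b^2=t(\chi^c_Bg)(\tfrac xt).
\]
The first term is the derivative of a nonnegative function, so $\limsup_{t\to\infty} I_{b^1}\geq0$. The weight $b^2$ is supported in $\{|x|\geq Bt\}$ and obeys $|\partial_tb^2|\lesssim A'B$ and $|\nabla b^2|\lesssim A'$. Hence $|I_{b^2}|\lesssim\tau_B$. Sending $t\to\infty$ and then $B\to\infty$, we find $e_A(\infty)\geq e_{A'}(\infty)$. By \eqref{A-limit}, we conclude that
\begin{equation}\label{A-monotone}
\beta\geq-e_A(\infty)\qtq{for all}A\geq A_0.
\end{equation}

\emph{Semicontinuity.} Let $\cU$ be as in Proposition~\ref{P:monotone}. The preceding arguments apply to any solution $v$ with data $v_0\in\cU$. By \eqref{A-monotone} and Proposition~\ref{P:monotone},
\[
\beta(v_0)\geq-e_A(t;v)-C_At^{-\frac1{60}}\qtq{for all}t\geq1,\quad A\geq A_0.
\]
We let $v_0\to u_0$, then $t\to\infty$, and finally $A\to\infty$. In view of \eqref{A-limit}, this gives $\liminf_{v_0\to u_0}\beta(v_0)\geq\beta(u_0)$.
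\end{proof}

%%%%%%%%%%%%%%%%%
\section{Radial solutions of finite variance}\label{S:radial}

In this section we assume that $u_0$ is radial, $xu_0\in L^2$, and $\beta(u_0)=0$. Constants may now depend on $u_0$. By \eqref{pc} and \eqref{binding}, we have $e(t)\to0$ as $t\to\infty$.

\begin{proposition}[Decay]\label{P:radial} We have $\|u(t)\|_{L^6}\to0$ as $t\to\infty$, and \eqref{core} holds for some $m_*\geq0$. If $m_*<M(Q)$, then $u$ scatters.
\end{proposition}

We begin with a Morawetz estimate, in which the focusing term is treated as in \cite{OgawaTsutsumi}. Fix a smooth convex function $\psi$ on $\R$ with $\psi(\rho)=0$ for $\rho\leq\frac12$ and $\psi(\rho)=\rho-\frac34$ for $\rho\geq1$. For $R>0$, set
\[
\Gamma_R(t)=R^2\int[\rho-\psi(\rho)]\,|u(t,x)|^2\,dx,\qtq{where}\rho=\frac{|x|^2}{R^2t}.
\]
Note that $0\leq\Gamma_R\leq R^2M$.

\begin{lemma}[Morawetz estimate]\label{L:morawetz} For all $T\geq1$ and $R>0$,
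\[
\int_T^{2T}\!\int_{|x|>R\sqrt t}|Du|^2\,dx\,dt+c\int_{T/4}^{T/2}\|u\|_{L^6}^6\,dt\leq\Gamma_R(T)-\Gamma_R(\tfrac T2)+\frac C{R^2}+\frac CT,
\]
where $c,C>0$ are independent of $T$ and $R$.
\end{lemma}

\begin{proof} We use \eqref{virial} with $b=R^2\psi(\rho)$. The space-time Hessian of $b$ is $\psi'$ times the Hessian of $|x|^2/t$, plus $R^{-2}\psi''$ times the tensor square of its gradient. Hence
\begin{align*}
\mathcal H_b(u)&=\tfrac8t\psi'|Du|^2+R^{-2}\psi''\bigl|\tfrac{|x|^2}{t^2}u+\tfrac{4i}tx\cdot\nabla u\bigr|^2\\
&\geq\tfrac4t\psi'|Du|^2+\tfrac4t\omega^2|\nabla|u||^2,\qtq{where}\omega=(\psi'+\rho\psi'')^{\frac12}.
\end{align*}
We also have $\Delta b=\frac4t\omega^2$ and $|\Delta^2b|\lesssim R^{-2}t^{-2}$.

As a function of $\rho$, $\omega$ is the square root of a nonnegative function with bounded second derivative, and so it is Lipschitz. It equals zero for $\rho\leq\frac12$ and one for $\rho\geq1$. Thus $|\nabla\omega|\lesssim(R^2t)^{-1/2}$, and \eqref{strauss} yields
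\[
\int\omega^2|u|^4\,dx\leq M\|\omega u\|_{L^\infty}^2\leq C(R^2t)^{-\frac12}\|\nabla(\omega|u|)\|_{L^2}\leq\bigl\|\omega\nabla|u|\bigr\|_{L^2}^2+\frac C{R^2t}.
\]
It follows that
\begin{equation}\label{mor1}
\frac d{dt}\Bigl[I_b(t)-\frac C{R^2t}\Bigr]\geq\frac4t\int_{|x|>R\sqrt t}|Du|^2\,dx.
\end{equation}
In particular, $I_b$ has a limit in $(-\infty,\infty]$ as $t\to\infty$. On the other hand, $I_b=8(E-e)-\Gamma_R'$, where $e\to0$ and $\Gamma_R$ is bounded. The limit must therefore equal $8E$. Integrating \eqref{mor1} over $[t,\infty)$ and using \eqref{pc}, we obtain
\[
\int_t^\infty\frac4s\int_{|x|>R\sqrt s}|Du|^2\,dx\,ds+8\mu(t)\leq\Gamma_R'(t)+\frac C{R^2t}+\frac C{t^2}.
\]
The lemma follows upon integrating over $t\in[\frac T2,T]$.
\end{proof}

In particular, there are constants $C_R$, which we may take nonincreasing in $R$, such that
\begin{equation}\label{mor2}
\int_T^{2T}\int_{|x|>R\sqrt t}|Du|^2\,dx\,dt\leq C_R\qtq{for all}T\geq1.
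\end{equation}

Let $n(\delta,t)=\|\chi_{\delta t}u(t)\|_{L^2}$. If $T\geq1$ and $\delta\sqrt T\geq1$, then \eqref{flux}, \eqref{mor2}, and Cauchy--Schwarz on dyadic intervals give
\[
\int_T^\infty|\partial_tn(\delta,t)|\,dt\lesssim\int_T^\infty\frac1{\delta t}\|Du\|_{L^2(|x|>\sqrt t)}\,dt\lesssim\frac1{\delta\sqrt T}.
\]
Thus $n(\delta,t)$ has a limit $n(\delta)$ as $t\to\infty$, which is nondecreasing in $\delta$. We define
\begin{equation}\label{def:m}
m_*=\lim_{\delta\to0}n(\delta)^2.
\end{equation}
Choosing $\delta=R/\sqrt T$ in the estimate above, we find
\begin{equation}\label{weak-core}
\limsup_{T\to\infty}\bigl|\|\chi_{R\sqrt T}u(T)\|_{L^2}^2-m_*\bigr|\lesssim R^{-1}\qtq{for}R\geq1.
\end{equation}
The next lemma improves this to \eqref{core}.

\begin{lemma}[No mass at the self-similar scale]\label{L:annulus} For all $0<R_1<R_2<\infty$,
\[
\lim_{t\to\infty}\int_{R_1\sqrt t\leq|x|\leq R_2\sqrt t}|u(t,x)|^2\,dx=0.
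\]
\end{lemma}

\begin{proof} \emph{Passage to a limit.} Let $T_n\to\infty$ and $u_n(t,x)=\sqrt{T_n}\,u(T_nt,\sqrt{T_n}x)$. Then
\[
(i\partial_t+\Delta)u_n=-|u_n|^2u_n+T_n^{-1}|u_n|^4u_n.
\]
Each $u_n$ has mass $M$ and obeys the bound in \eqref{mor2} for all $T\geq T_n^{-1}$. On compact subsets of $\mathcal O=(0,\infty)\times(\R^2\setminus\{0\})$, the sequence is therefore bounded in $L^2_tH^1_x$. By \eqref{strauss}, it is also bounded there in $L^4_tL^\infty_x$, and hence in $L^6_{t,x}$. Using the equation and the Aubin--Lions lemma, we may pass to a subsequence that converges in $L^2_{loc}(\mathcal O)$, and thus in $L^5_{loc}(\mathcal O)$. The limit $v\in L^\infty_tL^2_x$ is radial and solves
\begin{equation}\label{cubic}
(i\partial_t+\Delta)v=-|v|^2v
\end{equation}
on $\mathcal O$. From \eqref{mor2}, and from \eqref{weak-core} applied at two radii, we deduce
\begin{equation}\label{v-bounds}
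\int_T^{2T}\int_{|x|>R\sqrt t}|Dv|^2\,dx\,dt\leq C_R\qtq{and}\int_{|x|>R\sqrt t}|v(t,x)|^2\,dx\lesssim R^{-1}
\end{equation}
for all $R,T>0$ and almost every $t$.

It suffices to show that $v=0$. Indeed, let $\zeta\in C_c^\infty(\R^2\setminus\{0\})$. By \eqref{flux} and \eqref{mor2}, the functions $t\mapsto\|\zeta(x/t)u_n(t)\|_{L^2}$ are bounded in $H^1(1,2)$. If $v=0$, they tend to zero in $L^2(1,2)$, and hence also at $t=1$.

\emph{The pseudoconformal transformation.} Define $w$ by
\[
v(t,x)=\tfrac1{1+t}e^{\frac{i|x|^2}{4(1+t)}}w(s,y),\qquad s=\tfrac t{1+t},\quad y=\tfrac x{1+t}.
\]
Then $w$ solves \eqref{cubic} on $(0,1)\times(\R^2\setminus\{0\})$. For $R>0$, the function $f=\chi_R^cw$ satisfies
\[
(i\partial_s+\Delta)f=Uf+H,\qtq{where}U=-\mathbf 1_{\{|y|>R\}}|w|^2\qtq{and}H=[\Delta,\chi_R^c]w.
\]
Note that $H$ is supported in $\{R\leq|y|\leq2R\}$.

The region $|y|>R$ corresponds to $\Sigma_t=\{|x|>R(1+t)\}$, which is contained in $\{|x|>R\sqrt t\}$. By \eqref{v-bounds},
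\begin{equation}\label{v-bounds2}
\int_0^\infty\frac{\|Dv\|_{L^2(\Sigma_t)}}{1+t}\,dt\leq\sum_{T\in2^{\mathbb Z}}\frac{\sqrt{C_RT}}{1+T}\lesssim\sqrt{C_R},\qquad\|v(t)\|_{L^2(\Sigma_t)}^2\lesssim\frac{\sqrt t}{R(1+t)}.
\end{equation}
Together with \eqref{strauss}, this gives
\begin{equation}\label{U-bound}
\|U\|_{L^1_sL^\infty_y}=\int_0^\infty\|v\|_{L^\infty(\Sigma_t)}^2\,dt\lesssim R^{-1}\sqrt{C_R}.
\end{equation}
Since $\nabla-\frac{ix}{2(1+t)}=D+\frac{ix}{2t(1+t)}$, we also have
\[
\|H\|_{L^1_sL^2_y}\lesssim_R1+\int_0^\infty\frac{\|Dv\|_{L^2(\Sigma_t)}}{1+t}+\frac{\|v\|_{L^2(\Sigma_t)}}{t(1+t)}\,dt<\infty.
\]
Thus $f\in L^\infty_sL^2_y$ solves a Schr\"odinger equation with forcing in $L^1_sL^2_y$. Consequently $f\in C([0,1];L^2)$, and the second bound in \eqref{v-bounds2} shows that $f(0)=f(1)=0$.

\emph{Unique continuation.} First take $R=R_0$ so large that \eqref{U-bound} gives $\|U\|_{L^1_sL^\infty_y}\leq\eps_0$. By radial symmetry and the support property following Lemma~\ref{L:KPV}, we have $w=0$ for $|y|>2R_0$.

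Now let $R>0$ be arbitrary. Let $\lambda(s)$ be the least number $\lambda\geq2R$ such that $f(s)$ vanishes on $\{|y|>\lambda\}$; we have just shown that it is finite. By \eqref{U-bound}, there exists $\sigma>0$ such that $\|U\|_{L^1_sL^\infty_y}\leq\eps_0$ on every interval $[s_0,s_1]\subset[0,1]$ of length at most $\sigma$. On such an interval, we apply the support property with the affine function that agrees with $\lambda$ at the endpoints. We find that $\lambda$ lies below its chord. Hence $\lambda$ is convex on every subinterval of length $\sigma$, and therefore on $[0,1]$. As $\lambda(0)=\lambda(1)=2R$, we conclude that $w=0$ for $|y|>2R$. Since $R$ was arbitrary, $v=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:radial}] The limit \eqref{core} follows from Lemma~\ref{L:annulus} and \eqref{weak-core}. The function $\rho-\psi(\rho)$ vanishes at $\rho=0$ and equals $\frac34$ for $\rho\geq1$, so \eqref{core} implies that $\Gamma_R(t)\to\frac34R^2(M-m_*)$. Sending $T\to\infty$ and then $R\to\infty$ in Lemma~\ref{L:morawetz}, we obtain
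\[
\lim_{T\to\infty}\int_T^{2T}\|u(t)\|_{L^6}^6\,dt=0.
\]
Since $u\in L^\infty_tH^1_x$ and $\partial_tu\in L^\infty_tH^{-1}_x$, the map $t\mapsto u(t)$ is uniformly continuous into $L^6$. Thus $\|u(t)\|_{L^6}\to0$.

Finally, suppose that $m_*<M(Q)$. By \eqref{def:m}, there exist $\delta>0$ and $\kappa<1$ such that $M(\chi_{\delta t}u(t))\leq\kappa M(Q)$ for all large $t$. We apply \eqref{GN} to $e^{-i|x|^2/4t}\chi_{\delta t}u$ and use \eqref{strauss} in the region $|x|>\delta t$. This gives
\[
\|u\|_{L^4}^4\leq2\kappa\bigl(\|Du\|_{L^2}+Ct^{-1}\bigr)^2+Ct^{-1}\|Du\|_{L^2}.
\]
On the other hand, \eqref{pc} implies $\|Du\|_{L^2}^2\leq\frac12\|u\|_{L^4}^4+Ct^{-2}$. Together, these yield $\|Du\|_{L^2}\lesssim t^{-1}$ and $\|u\|_{L^4}^4\lesssim t^{-2}$. Thus $u\in L^4_{t,x}([0,\infty)\times\R^2)$. By \eqref{V} and Strichartz, $e^{-it\Delta}u(t)$ converges in $L^2$, and $u$ scatters by Lemma~\ref{L:criterion}.
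\end{proof}

%%%%%%%%%%%%%%%%%
\section{Proofs of the main results}\label{S:conclusion}

\begin{proof}[Proof of Theorem~\ref{T1}] By Proposition~\ref{P:binding}, $\beta$ is well defined and lower semicontinuous, and $\cT=\{\beta>0\}$. Thus $\cT$ is open, while $\cS$ is open by Lemma~\ref{L:criterion}. Scattering solutions tend to zero in $L^6$, so that $\beta=0$ on $\cS$. The three alternatives are therefore exhaustive and mutually exclusive. As $\cS$ and $\cT$ are disjoint and open, a boundary point of either set belongs to neither.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}] Let $E(\phi)<0$. The solution with data $\phi$ obeys
\[
4|E(\phi)|\leq\|u(t)\|_{L^4}^4\leq M^{\frac12}\|u(t)\|_{L^6}^3\qtq{for all}t,
\]
so that $\phi\in\cT$. The path $\sigma\mapsto e^{i\sigma\Delta}\phi$ is continuous and has constant norm in $H^1$. By Strichartz, for large $\sigma$ it satisfies \eqref{small} with $T=0$, and hence lies in $\cS$. Since $[0,\infty)$ is connected, Theorem~\ref{T1} shows that the path meets $\cE$.

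The free flow preserves mass, radial Schwartz functions, and complex Gaussians. It therefore suffices to exhibit suitable functions of negative energy. For $\alpha>1$, the Schwartz function $\phi=\alpha\lambda^{-1}Q(\cdot/\lambda)$ has mass $\alpha^2M(Q)$. As $Q$ attains equality in \eqref{GN}, we have
\[
E(\phi)=\tfrac{\alpha^2(1-\alpha^2)}{2\lambda^2}\|\nabla Q\|_{L^2}^2+\tfrac{\alpha^6}{6\lambda^4}\|Q\|_{L^6}^6<0\qtq{for large}\lambda.
\]
Similarly, the Gaussian $\alpha e^{-|x|^2/\lambda^2}$ has mass $m=\frac\pi2\alpha^2\lambda^2$ and energy $\alpha^2(\frac\pi2-\frac m8+\frac{\alpha^2m}{18})$. For fixed $m>4\pi$, this is negative when $\alpha$ is small.

Finally, suppose that $u_0\in\cE$ and that \eqref{resolution} holds. Let $g(t)=u(t)-e^{it\Delta}u_+$. As $\beta(u_0)=0$, there exist $t_n\to\infty$ such that $\|u(t_n)\|_{L^6}\to0$. Using H\"older's inequality for $u$, and the dispersive estimate and density for the free wave, we obtain
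\begin{equation}\label{vanish}
\lim_{n\to\infty}\sup_{x_0\in\R^2}\|g(t_n)\|_{L^2(B(x_0,R))}=0\qtq{for all}R>0.
\end{equation}
Given $\eps>0$, choose $R$ so that $\|w\|_{L^2(|x|>R)}<\eps$ for all $w\in\mathcal K$. By \eqref{resolution}, the $L^2$ norm of $g(t_n)$ outside the $N$ balls $B(x_j(t_n),R)$ is at most $N\eps+o(1)$. Together with \eqref{vanish}, this shows that $g(t_n)\to0$ in $L^2$. Lemma~\ref{L:criterion} now implies that $u$ scatters, contradicting $u_0\in\cE$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}] We apply Proposition~\ref{P:radial}. Since $u$ does not scatter, we have $m_*\geq M(Q)$. Decay in $L^p$ for $2<p<\infty$ follows by interpolating the decay in $L^6$ with the uniform bound in $H^1$.
\end{proof}

\begin{thebibliography}{100}

\bibitem{CarlesSparber} R. Carles and C. Sparber, \emph{Orbital stability versus scattering in the cubic-quintic Schr\"odinger equation.} Rev. Math. Phys. \textbf{33} (2021), 2150004.

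\bibitem{Cazenave} T. Cazenave, \emph{Semilinear Schr\"odinger equations.} Courant Lecture Notes in Mathematics \textbf{10}, Amer. Math. Soc., Providence, RI, 2003.

\bibitem{Cheng} X. Cheng, \emph{Scattering for the mass super-critical perturbations of the mass critical nonlinear Schr\"odinger equations.} Illinois J. Math. \textbf{64} (2020), 21--48.

\bibitem{Derezinski} J. Derezi\'nski, \emph{Asymptotic completeness of long-range $N$-body quantum systems.} Ann. of Math. (2) \textbf{138} (1993), 427--476.

\bibitem{GinibreVelo} J. Ginibre and G. Velo, \emph{On a class of nonlinear Schr\"odinger equations. II. Scattering theory, general case.} J. Funct. Anal. \textbf{32} (1979), 33--71.

\bibitem{Graf} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof.} Comm. Math. Phys. \textbf{132} (1990), 73--101.

\bibitem{KPV} C. E. Kenig, G. Ponce, and L. Vega, \emph{On unique continuation for nonlinear Schr\"odinger equations.} Comm. Pure Appl. Math. \textbf{56} (2003), 1247--1262.

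\bibitem{KMV} R. Killip, J. Murphy, and M. Visan, \emph{Scattering for the cubic-quintic NLS: crossing the virial threshold.} SIAM J. Math. Anal. \textbf{53} (2021), 5803--5812.

\bibitem{KOPV} R. Killip, T. Oh, O. Pocovnicu, and M. Visan, \emph{Solitons and scattering for the cubic-quintic nonlinear Schr\"odinger equation on $\mathbb{R}^3$.} Arch. Ration. Mech. Anal. \textbf{225} (2017), 469--548.

\bibitem{KwakKwon} B. Kwak and S. Kwon, \emph{A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation.} Preprint {\tt arXiv:2602.21968}.

\bibitem{LiuSoffer} B. Liu and A. Soffer, \emph{A general scattering theory for nonlinear and non-autonomous Schr\"odinger type equations: a brief description.} {\tt arXiv:2012.14382}.

\bibitem{MMR} Y. Martel, F. Merle, and P. Rapha\"el, \emph{Blow up for the critical generalized Korteweg--de Vries equation. I: Dynamics near the soliton.} Acta Math. \textbf{212} (2014), 59--140.

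\bibitem{MerleRaphael} F. Merle and P. Rapha\"el, \emph{On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation.} J. Amer. Math. Soc. \textbf{19} (2006), 37--90.

\bibitem{Murphy} J. Murphy, \emph{Threshold scattering for the 2d radial cubic-quintic NLS.} Comm. Partial Differential Equations \textbf{46} (2021), 2213--2234.

\bibitem{Nakanishi} K. Nakanishi, \emph{Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions $1$ and $2$.} J. Funct. Anal. \textbf{169} (1999), 201--225.

\bibitem{NakanishiSchlag} K. Nakanishi and W. Schlag, \emph{Global dynamics above the ground state energy for the cubic NLS equation in 3D.} Calc. Var. Partial Differential Equations \textbf{44} (2012), 1--45.

\bibitem{OgawaTsutsumi} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation.} J. Differential Equations \textbf{92} (1991), 317--330.

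\bibitem{Soffer} A. Soffer, \emph{A new paradigm for scattering theory of linear and nonlinear waves: review and open problem.} {\tt arXiv:2408.14269}.

\bibitem{Strauss} W. A. Strauss, \emph{Existence of solitary waves in higher dimensions.} Comm. Math. Phys. \textbf{55} (1977), 149--162.

\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations.} Dyn. Partial Differ. Equ. \textbf{4} (2007), 1--53.

\bibitem{Weinstein} M. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates.} Comm. Math. Phys. \textbf{87} (1983), 567--576.

\bibitem{YZL} B. Yang, L. Zhang, and B. Liu, \emph{Nonradial threshold scattering for the planar cubic--quintic NLS.} Preprint {\tt arXiv:2611.23741}.

\end{thebibliography}
\end{document}
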